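\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\A}{\mathcal A}
\newcommand{\LL}{\mathcal L}

\begin{document}

\title[Van der Corput constants of polynomials]{Van der Corput constants of polynomials along the integers and the primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine exactly which intersective polynomials, evaluated at the integers or at the primes, have the van der Corput property with a power saving. We also show that the logarithm of the van der Corput constant has three different orders of magnitude, represented by $n^2+n$, $n^4+n^2$ and $n^2$, according to the $p$-adic symmetry of the set of values. The results for primes rest on an unconditional reweighting of the primes under which all polynomial exponential sums have power-saving error terms.
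\end{abstract}

\maketitle

\section{Introduction}

T. Kamae and M. Mend\`es France showed in \cite{KM} that S\'ark\"ozy's theorems on difference sets follow from the existence of certain non-negative trigonometric polynomials. Write $e(x)=\exp(2\pi ix)$.

\begin{Definition}
A \emph{witness} for a finite set $D\subset\Z^k$ is a function
\[
T(\theta)=a_0+\operatorname{Re}\sum_{u\in D\setminus\{0\}}a_ue(u\cdot\theta)
\]
with $T\ge0$ on $\mathbb T^k$ and $T(0)=1$. The \emph{van der Corput constant} $\gamma(D)$ is the infimum of $a_0$ over all witnesses.
\end{Definition}

A subset of $\Z^k\setminus\{0\}$ is a van der Corput set exactly when it has finite subsets with arbitrarily small constant (see \cite{Mo}, \cite{BL}). Let $\A$ be either $\mathbb N$ or the set $\mathcal P$ of primes. For $h\in\Z[x]^k$ put
\[
\gamma_h(X)=\gamma\big(\{h(n):n\in\A,\ n\le X\}\big),\qquad \LL_h(X)=\log\frac1{\gamma_h(X)}.
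\]

\begin{Theorem}[\cite{KM}, \cite{BL}, \cite{BKMST}]\label{old}
Let $g\in\Z[x]$ be non-zero with $g(0)=0$, and let $\alpha_1,\dots,\alpha_k\in\mathbb N$. Then $\gamma_h(X)\to0$ in each of the following cases.
\begin{enumerate}[(i)]
\item $\A=\mathbb N$ and $h=g$.
\item $\A=\mathcal P$ and $h(x)=g(x\pm1)$.
\item $\A=\mathcal P$ and $h(x)=((x\pm1)^{\alpha_1},\dots,(x\pm1)^{\alpha_k})$.
\end{enumerate}
\end{Theorem}

Bergelson, Kolesnik, Madritsch, Son and Tichy \cite{BKMST} also allow coordinates $[(p\pm1)^\beta]$ with $\beta\notin\mathbb N$, which we do not treat. Our subject is the true rate of convergence in Theorem \ref{old}. For the squares this question goes back to Ruzsa and Montgomery \cite{Mo}.

\begin{Remark} The closest earlier results are the following.
\begin{enumerate}
\item Slijep\v cevi\'c \cite{Sl} saved a power of $\log X$ for the squares. Nin\v cevi\'c and Slijep\v cevi\'c did the same for odd polynomials (see \cite{FLMMR}).
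\item Green \cite{Gr} proved $\gamma_h(X)\ll X^{-c}$ for the shifted primes $p-1$. Fan, Lott, Magyar, Matolcsi and Ruzsa \cite{FLMMR} recently proved such a power saving for the cubes.
\item For the squares, Fan and Lott \cite{FL} obtained a saving of $\exp(-c\sqrt{\log X\log\log X})$ by the van der Corput method, and showed that this method cannot save a power. We know that paper only through the account in \cite{FLMMR}, and we claim no priority for $h(n)=n^2$.
\item The preprint \cite{OAI} claims a power saving for the \emph{density} of sets with no difference $h(n)$, $n\in\mathbb N$, for every intersective $h$. Density bounds give no upper bound for $\gamma_h$.
\end{enumerate}
\end{Remark}

Put $U_p=\Z_p$ if $\A=\mathbb N$, and $U_p=\Z_p^\times$ if $\A=\mathcal P$.

\begin{Definition}
A map $h=(h_1,\dots,h_k)\in\Z[x]^k$ is \emph{intersective} (along $\A$) if $1,h_1,\dots,h_k$ are linearly independent and $h$ has a zero $z_p\in U_p$ for every prime $p$. It is \emph{odd} if, in addition, all $z_p$ can be taken equal to one integer $z$ with $h(z-x)=-h(z+x)$.
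\end{Definition}

For $k=1$ the rate is governed by the symmetric part of the $p$-adic value set,
\[
\Sigma_p=h(U_p)\cap\big(-h(U_p)\big).
\]

\begin{Definition}
An intersective $h\in\Z[x]$ is
\begin{itemize}
\item of \emph{type I} if $0$ is a limit point of $\Sigma_p$ for all large $p$;
\item of \emph{type II} if it is not of type I, but $\Sigma_p$ is infinite for all large $p$;
\item of \emph{type III} if $\Sigma_p=\{0\}$ for infinitely many $p$.
\end{itemize}
\end{Definition}

\begin{Theorem}[see Sections 4 and 5]\label{main}
Let $h\in\Z[x]$ be intersective along $\mathbb N$ or along $\mathcal P$. Then $\gamma_h(X)\ll X^{-c}$ for some $c>0$ if and only if $h$ is of type I. More precisely, for large $X$,
\[
\LL_h(X)\asymp
\begin{cases}
\log X&\text{if $h$ is of type I},\\
(\log X)^{2/3}&\text{if $h$ is of type II},\\
\sqrt{\log X\log\log X}&\text{if $h$ is of type III},
\end{cases}
\]
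and every $h$ which is not of type I satisfies
\[
\sqrt{\log X\log\log X}\ll\LL_h(X)\ll(\log X)^{2/3}.
\]
\end{Theorem}

Every intersective polynomial without repeated roots is of type I. So the failure of a power saving for the squares is exceptional, even among quadratics. To our knowledge the power saving is new already for $n^2+n$ and for $p^2-1$. The polynomial $n^4+n^2$ is of type II, and all even powers are of type III. These examples are checked in Section 6.

\begin{Remark}\label{rest}
The criterion for a power saving covers every intersective polynomial, but we have not proved that the three types are exhaustive. For a polynomial of none of these types, $h(x)+h(y)$ would be reducible over $\mathbb C$, and $h$ would have two non-zero critical values with sum zero. We know no intersective polynomial outside the three types.
\end{Remark}

The upper bounds for $\gamma_h$ extend to $\Z^k$.

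\begin{Theorem}[see Section 4]\label{multi}
Every intersective $h\in\Z[x]^k$ satisfies $\LL_h(X)\gg\sqrt{\log X\log\log X}$ for large $X$. If $h$ is odd, then $\LL_h(X)\asymp\log X$.
\end{Theorem}

This gives the order of $\LL_h$ in part (iii) of Theorem \ref{old}.

\begin{Corollary}[see Section 6]\label{powers}
Let $\A=\mathcal P$ and $h(x)=((x\pm1)^{\alpha_1},\dots,(x\pm1)^{\alpha_k})$, with distinct $\alpha_i\in\mathbb N$ and a common sign. If all $\alpha_i$ are odd, then $\LL_h(X)\asymp\log X$. Otherwise $\LL_h(X)\asymp\sqrt{\log X\log\log X}$.
\end{Corollary}

The primes are handled by Theorem \ref{ud}. As in \cite{Gr}, the main input is a log-free zero density estimate. Green dominates the contribution of the zeros by a damping term, whereas we cancel it by inverting a Gram matrix. In particular this gives a short proof of his theorem.

Two ideas in Section 4 come from earlier work. Geometric mixtures of measures concentrating at a root, and the truncation of their product, are used for cubes in \cite{FLMMR}, following Matolcsi and Ruzsa. Averaging over scales, so that one scale pays for the error at the preceding one, is in the spirit of \cite{KM} and \cite{Sl}. The matching bounds in Section 5 come from Harnack's inequality.

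\section{Equidistribution}

In this section we put weights on $\A$ for which the circle method has power-saving errors. We first fix some notation for the whole paper.
\begin{enumerate}
\item Polynomials in one variable have degree at most $d$. Implied constants, and the positive constants $c,C$, may depend on $d$ and $h$. The variables $X,Y$ are large.
\item For $x\in\Q_p$ we put $e(x)=e(x')$, where $x'\in\Z[1/p]$ and $x-x'\in\Z_p$.
\item $\nu$ is the Haar probability measure on $U=\prod_pU_p$. A function on $\Z$ of period $q$ is also viewed as a function on $U$. Its integral is its mean over all residues modulo $q$ if $\A=\mathbb N$, and over the reduced residues if $\A=\mathcal P$.
\item $W\ge0$ is a fixed smooth function supported in $[\frac14,\frac34]$ with $\int W=1$. For a real polynomial $f=\sum\beta_jx^j$ we write
\[
\|f\|_Y=\max_{j\ge1}|\beta_j|Y^j,\qquad I_Y(f)=\int W(s)e(f(Ye^s))\,ds.
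\]
\item A \emph{splitting} of $f$ is a decomposition $f=f_1+f_2$ in which the non-constant coefficients of $f_1$ are rational. If $q$ is their least common denominator, the \emph{size} of the splitting at scale $Y$ is $\max(q,\|f_2\|_Y)$.
\end{enumerate}

\begin{Theorem}\label{ud}
There are $\delta\in(0,\frac1{10})$ and, for each large $Y$, complex weights $w_Y(n)$ supported on $\A\cap[Y,eY]$, such that the following holds for all real polynomials $f$.
\begin{enumerate}[(i)]
\item If $f=f_1+f_2$ is a splitting of size at most $Y^\delta$, then
\[
\sum_nw_Y(n)e(f(n))=I_Y(f_2)\int_Ue(f_1)\,d\nu+O(Y^{-\delta}).
\]
\item For each $\delta_1>0$ there is $\delta_2>0$ such that this sum is $O(Y^{-\delta_2})$ whenever $f$ has no splitting of size at most $Y^{\delta_1}$.
\end{enumerate}
\end{Theorem}

We need four classical estimates.

\begin{Lemma}\label{complete}
Let the non-constant coefficients of $f\in\Q_p[x]$ have least common denominator $p^n$, where $n\ge1$.
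\begin{enumerate}[(i)]
\item The mean of $e(f)$ over $\Z_p$, with at most two residue classes modulo $p$ removed, is $O(p^{-\max(1/2,\,n/(d+1))})$.
\item For every character $\chi$ modulo $p^n$, the mean of $\chi e(f)$ over $\Z_p^\times$ is $O(p^{-n/(d+1)})$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Part (ii) is the bound of Cochrane and Zheng \cite{CZ}. By Hua's bound, the integral of $e(f)$ over $\Z_p$ is $O(p^{-n/d})$. The same holds for the integral over one residue class, since $f(a+px)$ has denominator at least $p^{n-d}$. For the bound $O(p^{-1/2})$ we may assume $p>d$. It is Weil's bound if $n=1$. If $n\ge2$, only the at most $d-1$ classes on which $p^nf'\equiv0\pmod p$ contribute.
\end{proof}

\begin{Lemma}\label{osc}
Uniformly in $m\in\mathbb R$, one has $\int W(s)e(f(Ye^s)-ms)\,ds\ll\|f\|_Y^{-1/(d+1)}$.
\end{Lemma}

\begin{proof}
The derivatives of the phase of orders $2,\dots,d+2$ are $O(\|f\|_Y)$. By Vandermonde's determinant, at each point one of those of orders $2,\dots,d+1$ is $\gg\|f\|_Y$ in modulus. Apply van der Corput's lemma on $O(1)$ subintervals.
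\end{proof}

\begin{Lemma}[Weyl, Vinogradov]\label{minor}
There is $C$ such that, if $Z\ge\log Y$ and $f$ has no splitting of size at most $Z^C$, then for all $Y'\le eY$
\[
\sum_{n\le Y'}e(f(n))\ll\frac YZ\qquad\text{and}\qquad\sum_{p\le Y'}e(f(p))\log p\ll\frac YZ.
\]
\end{Lemma}

\begin{proof}
We use Weyl's lemma in the following form \cite[Theorem 8.6 and erratum]{GT}. Let $g=\sum\alpha_{\mathbf j}\mathbf n^{\mathbf j}$ have bounded degree in one or two variables, and let $0<\epsilon<\frac12$. Suppose that the sum of $e(g)$ over a box in $\prod[1,N_i]$ has modulus at least $\epsilon\prod N_i$. Then either some $N_i\le\epsilon^{-O(1)}$, or there is a positive integer $q\le\epsilon^{-O(1)}$ with $\operatorname{dist}(q\alpha_{\mathbf j},\Z)\le\epsilon^{-O(1)}\mathbf N^{-\mathbf j}$ for all $\mathbf j\ne0$.

There is always a splitting of size at most $Y^d$, so $Z<Y^{d/C}$. The first bound now follows at once.

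If the second bound fails, apply Vaughan's identity \cite[Chapter 13]{IK} with both parameters equal to $Z^{C'}$. Below, the exponents $O(1)$ do not depend on $C'$. A large sum of the first kind gives $m\le Z^{2C'}$ such that $\sum_ne(f(mn))$, over an interval in $[1,eY/m]$, has modulus at least $Z^{-O(1)}Y/m$. Weyl's lemma then gives a splitting of size at most $Z^{2dC'+O(1)}$.

In a large bilinear sum, pass to a dyadic box $m\asymp M$, $n\asymp N$ with $M,N\gg Z^{C'}$ and $MN\ge YZ^{-O(1)}$. Remove the condition $mn\le Y'$ by Perron's formula and apply Cauchy's inequality twice. For some $m',n'$ this gives
\[
\Big|\sum_{m,n}e\big(f(mn)-f(m'n)-f(mn')\big)\Big|\ge Z^{-O(1)}MN.
\]
The coefficient of $m^jn^j$ in this phase is the $j$-th coefficient of $f$. For large $C'$, Weyl's lemma gives a splitting of size $Z^{O(1)}$. Both conclusions contradict the hypothesis when $C$ is large.
\end{proof}

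\begin{Lemma}[{\cite[\S6, Th\'eor\`eme 14]{Bo2}}]\label{zeros}
There are absolute constants $c_1\in(0,1)$ and $c_2$ with the following property. Consider the zeros $\rho$ with $|\operatorname{Im}\rho|\le T_0$ of all $L(s,\chi)$ with $\chi$ primitive of conductor at most $T_0$. At most one of them has $\operatorname{Re}\rho\ge1-c_1/\log T_0$. If it exists, it is a simple real zero $\beta^*$ belonging to a quadratic character $\chi^*$. For $\frac12\le\alpha\le1$, the number of the other zeros with $\operatorname{Re}\rho\ge\alpha$ is $O(\Delta_0T_0^{c_2(1-\alpha)})$. Here $\Delta_0=(1-\beta^*)\log T_0$ if $\beta^*$ exists, and $\Delta_0=1$ otherwise.
\end{Lemma}

A \emph{frequency} is a pair $\omega=(\chi,m)$, where $\chi$ is a primitive Dirichlet character and $m\in\Z$. Its height $|\omega|$ is the maximum of $|m|$ and the conductor of $\chi$. The frequencies form a group, written multiplicatively, and $|\omega\omega'|\le2|\omega||\omega'|$. For a prime $p$ put $s_p=\log(p/Y)$ and $\omega(p)=\chi(p)e(ms_p)$. For a weight $v$ on the primes put $\hat v(\omega)=\sum_pv(p)\omega(p)$.

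\begin{Proposition}\label{reweight}
For each $A\ge4$ there is $c>0$ such that, for every large $Y$, there are $R\ge Y^c$ with $R^A\le Y^{1/2}$ and a weight $v$ on the primes with $-\frac14<s_p<\frac54$ which satisfy:
\begin{enumerate}[(a)]
\item $\hat v(\omega)=1_{\omega=1}$ for $|\omega|\le R$;
\item $\sum_{|\omega|\le R^{A/2}}|\hat v(\omega)|\le3$;
\item $v(p)=\frac{\log p}p\sum_i\chi_i(p)G_i(s_p)$, a finite sum in which the characters $\chi_i$ have modulus at most $R^2$ and $\sum_i\|G_i\|_{C^1}\ll R^2$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $T_0=Y^\kappa$, where $\kappa$ is a small absolute constant, and let $R_1=T_0^{1/(2A)}$. Summing Lemma \ref{zeros} over strips of width $c_1/\log T_0$ gives
\begin{equation}\label{zerosum}
\sum_{\rho\ne\beta^*,\ \operatorname{Re}\rho\ge1/2}Y^{\operatorname{Re}\rho-1}\ll\Delta_0\sum_{i\ge1}e^{c_1c_2(i+1)-c_1i/\kappa}\ll\Delta_0e^{-c_1/\kappa}.
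\end{equation}
We distinguish two cases.

If $\chi^*$ exists and has conductor $q^*\le R_1$, put $R=R_1$, $\Delta=\Delta_0$ and $y(s)=(Ye^s)^{\beta^*-1}$. The classical bound $1-\beta^*\gg(q^*)^{-1/2}(\log q^*)^{-2}$ gives $\Delta^{-1}\ll R$.

Otherwise put $R=R_1^{1/A}$, $\Delta=1$ and $y=0$, so that the terms containing $\chi^*$ below are absent. In this case no character of conductor at most $R^A$ is exceptional.

In both cases $R^A\le T_0^{1/2}$ and $\Delta_0\le\Delta$. Fix a smooth $V$ supported in $(-\frac14,\frac54)$ with $\sum_{n\in\Z}V(s+n)=1$. Then $\int V(s)e(ms)\,ds=1_{m=0}$. Put $V_0=V/(1-y^2)$ and $V_1=yV_0$. On the support of $V$ we have $1-y^2\gg\Delta$, and the derivatives of $y$ are $O(\Delta)$. Hence $\|V_i\|_{C^N}\ll_N\Delta^{-1}$. Define
\[
v_0(p)=\frac{\log p}p\big(V_0(s_p)+\chi^*(p)V_1(s_p)\big).
\]
We claim that
\begin{equation}\label{wiener}
\sum_{|\omega|\le R^A}|\hat v_0(\omega)-1_{\omega=1}|\le\tfrac12.
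\end{equation}

For primitive $\chi$ and $G(s)=V_i(s)e(ms)$, the explicit formula reads
\begin{multline*}
\sum_n\frac{\Lambda(n)}n\chi(n)G\Big(\log\frac nY\Big)\\
=1_{\chi=1}\int G-\sum_{L(\rho,\chi)=0}\int G(s)(Ye^s)^{\rho-1}\,ds,
\end{multline*}
where trivial zeros are included. We apply it to $\chi$ with $V_0$, and to the primitive character inducing $\chi\chi^*$ with $V_1$. All conductors which occur are at most $T_0$. The pole and the zero $\beta^*$ together contribute $\int(V_0-yV_1)e(ms)\,ds=1_{m=0}$ if $\chi=1$. They contribute $\int(V_1-yV_0)e(ms)\,ds=0$ if $\chi=\chi^*$, and nothing otherwise.

By integration by parts, any other non-trivial zero contributes
\[
O_N\big(\Delta^{-1}Y^{\operatorname{Re}\rho-1}(1+|\operatorname{Im}\rho+2\pi m|)^{-N}\big).
\]
Now sum over $\omega$. The zeros with $|\operatorname{Im}\rho|>T_0$ give $o(1)$, since $|m|\le T_0^{1/2}$. The remaining zeros with $\operatorname{Re}\rho<\frac12$ and the proper prime powers give $O(T_0^{O(1)}Y^{-1/2})=o(1)$. By \eqref{zerosum}, all other zeros give $O(e^{-c_1/\kappa})$. This proves \eqref{wiener} for small $\kappa$.

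By \eqref{wiener}, the matrix $\big(\hat v_0(\omega\overline{\omega'})\big)_{|\omega|,|\omega'|\le R}$ differs from the identity by an operator of norm at most $\frac12$ on $\ell^1$. So there are coefficients with $\sum|a_{\omega'}|\le2$ such that
\[
v(p)=v_0(p)\sum_{|\omega'|\le R}a_{\omega'}\overline{\omega'(p)}
\]
satisfies (a). Since $2R\cdot R^{A/2}\le R^A$, (b) follows from \eqref{wiener}. Part (c) follows from the definition of $v$ and the bound $\Delta^{-1}\ll R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ud}]
For $\A=\mathbb N$ take $w_Y(n)=W(\log(n/Y))/n$. Comparing the sum over each class modulo $q$ with an integral gives (i), with error $O(q(1+\|f_2\|_Y)/Y)$. Part (ii) follows from Lemma \ref{minor} by partial summation.

For $\A=\mathcal P$, apply Proposition \ref{reweight} with $A$ large in terms of $d$, and take $w_Y(p)=W(s_p)v(p)$. Suppose first that $f=f_1+f_2$ is a splitting of size at most $Z$, where $Z=R^{1/2}$ or $Z=R^{A/4}$. Expand $e(f_1)$ in characters modulo $q$, and expand the $1$-periodic extension of $W(s)e(f_2(Ye^s))$ in a Fourier series. On the support of $v$ this gives
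\[
W(s_p)e(f(p))=\sum_\omega\Phi(\omega)\omega(p),\qquad\Phi(1)=I_Y(f_2)\int_Ue(f_1)\,d\nu.
\]
We have $\Phi(\chi,m)\ll_N(Z/|m|)^N$ and $\sum_p|v(p)|\ll R^2$. Therefore
\[
\sum_pw_Y(p)e(f(p))=\sum_{|\omega|\le Z^2}\Phi(\omega)\hat v(\omega)+O(R^{-1}).
\]
With $Z=R^{1/2}$, property (a) proves (i).

If the size of the splitting lies in $(Y^{\delta_1},R^{A/4}]$, then $\Phi(\omega)\ll Y^{-\delta_1/(d+2)}$ for all $\omega$. This follows from Lemma \ref{complete}(ii), the Chinese remainder theorem and Lemma \ref{osc}. In this case (ii) follows from (b).

Finally, suppose that $f$ has no splitting of size at most $R^{A/4}$. Then $f(x)+bx/r$ has none of size at most $R^{A/4-2}$ when $b\in\Z$ and $r\le R^2$. Expand the $\chi_i$ in (c) into additive characters, and apply Lemma \ref{minor} with $Z=R^5$ and partial summation. The sum is $O(R^2\cdot R^2\cdot R^{-5})=O(R^{-1})$.
\end{proof}

\section{Values of polynomials in $\Z_p$}

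From now on $h\in\Z[x]^k$ is intersective and $\ell=d!$. For a measure $\mu$ on $U_p$ and $\xi\in(\Q_p/\Z_p)^k$ write
\[
\tilde\mu(\xi)=\int e(\xi\cdot h(x))\,d\mu(x).
\]
We say that $\mu$ has \emph{level} $n$ if it is a linear combination of uniform measures on residue classes modulo $p^n$. With a large constant $C_0=C_0(h)$, put
\[
b_n=\min\big(1,\,C_0p^{-\max(1/2,\,n/(d+1))}\big)\qquad(n\ge1).
\]

\begin{Definition}
A sequence $(\kappa_j)_{j\ge0}$ of probability measures on $U_p$ is \emph{graded} if, for each $\xi\ne0$, we have $|\tilde\kappa_0(\xi)|\le b_1$ and there is $j^*\ge0$ with
\[
\tilde\kappa_j(\xi)=1\quad(j\ge j^*),\qquad|\tilde\kappa_j(\xi)|\le b_{j^*-j}\quad(j<j^*).
\]
\end{Definition}

Every graded sequence satisfies
\begin{equation}\label{variation}
\sum_{j\ge1}|\tilde\kappa_j(\xi)-\tilde\kappa_{j-1}(\xi)|\le1+2\sum_{n\ge1}b_n=1+O(p^{-1/2}).
\end{equation}
Let $\nu_0$ be uniform on $U_p$, and for $j\ge1$ let $\nu_j$ be uniform on $z_p+p^j\Z_p$.

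\begin{Lemma}\label{graded}
The sequence $(\nu_j)$ is graded.
\end{Lemma}

\begin{proof}
Let $j^*$ be the least $j\ge0$ with $\xi\cdot h(z_p+p^jx)\in\Z_p[x]$. This polynomial has no constant term, and increasing $j$ by one multiplies each coefficient by a positive power of $p$. So for $j<j^*$ its denominator is at least $p^{j^*-j}$, and Lemma \ref{complete}(i) applies. For large $p$ the polynomials $1,h_1,\dots,h_k$ are independent modulo $p$, so $j^*\ge1$. For the remaining $p$ we have $b_1=1$.
\end{proof}

In the next two lemmas $k=1$ and $p$ is large in terms of $h$. Define
\[
S_j=\{p^{-j}u\bmod p:\ u\in h(U_p)\cap p^j\Z_p^\times\}\subset\F_p^\times.
\]
Let $N(t)$ be the number of classes $x$ modulo $p$ in $U_p$ with $h(x)\equiv t$. We use Bombieri's estimate \cite[Theorem 6]{Bo1}: if a coordinate $t$ is non-constant on every component of a curve of bounded degree over $\F_p$, then for $p\nmid a$ the sum of $e(at/p)$ over the $\F_p$-points is $O(\sqrt p)$. Applied to the curves $h(x_1)=\dots=h(x_i)=t$ and $h(x)=-h(y)=t$, it gives, for $1\le i\le d$,
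\begin{equation}\label{curves}
\sum_tN(t)^ie(at/p)\ll\sqrt p,\qquad\sum_tN(t)N(-t)e(at/p)\ll\sqrt p.
\end{equation}

\begin{Lemma}\label{sets}\mbox{}
\begin{enumerate}[(i)]
\item For $j\ge0$ and $p\nmid a$, one has $\sum_{t\in S_j}e(at/p)\ll\sqrt p$.
\item If $h$ is not of type I, then for a set of primes of positive density $S_j\cap(-S_j)=\emptyset$ for all $j\ge1$.
\item If $h$ is of type III, the same is true with all $j\ge0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Since $p$ is large, every $x\in U_p$ with $p\mid h(x)$ is congruent to a unique root $z\in U_p$. Moreover $h(z+x)=a_zx^{m_z}+\cdots$, where $m_z$ is the multiplicity and $a_z$ is a unit. Hence
\begin{equation}\label{Sj}
S_j=\bigcup_{z:\ m_z\mid j}a_z(\F_p^\times)^{m_z}\qquad(j\ge1).
\end{equation}
Thus $S_j\subset S_\ell=S_{2\ell}=\cdots$, and each $S_j$ is a union of cosets of the $\ell$-th powers. Gauss sums give (i) for $j\ge1$. For $j=0$, write $1_{N(t)\ge1}$ as a polynomial of degree $d$ in $N(t)$ and use \eqref{curves}.

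If $m_z\mid j$ and $j\ge1$, then $p^{-j}h(z+p^{j/m_z}x)\equiv a_zx^{m_z}\pmod p$. Hensel's lemma therefore gives the following.
\begin{itemize}
\item[$(*)$] For $j\ge1$ and $t\in S_j$, some residue class in $U_p$, of modulus at most $p^{j+1}$, is mapped by $h$ onto $p^j(t+p\Z_p)$, with uniform measure going to uniform measure.
\end{itemize}
So $0$ is a limit point of $\Sigma_p$ if and only if $S_\ell\cap(-S_\ell)\ne\emptyset$.

Next suppose that $S_0\cap(-S_0)\ne\emptyset$, say $h(x)\equiv-h(y)\not\equiv0$. If $h'(x)$ or $h'(y)$ is a unit, Hensel's lemma shows that $\Sigma_p\ne\{0\}$. Otherwise $x,y$ are congruent to zeros $x',y'\in U_p$ of $h'$. The number $h(x')+h(y')$ is divisible by $p$ and lies in a fixed finite set of algebraic numbers. It is therefore zero, and again $\Sigma_p\ne\{0\}$.

It follows that the conclusions of (ii) and (iii) hold for infinitely many $p$. By \eqref{Sj}, each of them is a first-order statement about $\F_p$. By Ax's theorem \cite{Ax}, the primes satisfying such a statement are determined, up to finitely many, by their Frobenius classes in a number field. Chebotarev's theorem now gives positive density.
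\end{proof}

\begin{Lemma}\label{sigma0}
If $\Sigma_p$ is infinite, there is a probability measure $\sigma_0$ on $U_p$ of level $1$ such that $\tilde\sigma_0(\xi)$ is real, is $O(p^{-1/2})$ when $\xi$ has denominator $p$, and vanishes for larger denominators.
\end{Lemma}

\begin{proof}
Some absolutely irreducible component of $h(x)+h(y)=0$ has infinitely many $\Q_p$-points, so it is defined over $\Q_p$. As $p$ is large, its reduction is absolutely irreducible (Noether--Ostrowski). Weil's theorem then gives $\sum_tN(t)N(-t)\gg p$.

Discard the $O(1)$ residues $t$ for which $t$ or $-t$ is a critical value of $h$ modulo $p$. For each remaining $t$, spread mass proportional to $N(t)N(-t)$ uniformly over one class with $h(x)\equiv t$. The image of this measure under $h$ is symmetric and is uniform on classes modulo $p$. Now use \eqref{curves}.
\end{proof}

\begin{Lemma}\label{symmetric}
Let $h$ be of type I, or odd with any $k$. For large $p$ there is a graded sequence $(\sigma_i)$ such that $\sigma_i$ has level $\ell i+1$ and every $\tilde\sigma_i$ is real.
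\end{Lemma}

\begin{proof}
If $h$ is odd, let $\sigma_0$ be uniform on $\{x\in U_p:2z-x\in U_p\}$, and let $\sigma_i=\nu_i$ for $i\ge1$. These measures are invariant under $x\mapsto2z-x$, and the proof of Lemma \ref{graded} applies.

If $h$ is of type I, take $\sigma_0$ from Lemma \ref{sigma0}. For $i\ge1$, use $(*)$ to find $\sigma_i$ whose image under $h$ is uniform on the union of the sets $p^{\ell i}(t+p\Z_p)$, $t\in S_\ell\cap(-S_\ell)$. This set of residues $t$ is a non-empty symmetric union of cosets of the $\ell$-th powers. So $\tilde\sigma_i(\xi)$ is real. It equals $1$, $O(p^{-1/2})$ or $0$ according as the denominator of $p^{\ell i}\xi$ is $1$, $p$ or larger.
\end{proof}

\section{Application to van der Corput sets}

We first construct the arithmetic part of a witness. Let $K$ be a large integer and $C_1$ a large constant, and put
\[
P=\begin{cases}
C_1&\text{if $h$ is of type I or odd},\\
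C_1K&\text{if $h$ is of type II},\\
C_1(K/\log K)^2&\text{in all other cases}.
\end{cases}
\]

\begin{Proposition}\label{arith}
There are $Q\le\exp(CK\sqrt P)$ and $\psi(x)=\sum_yc_ye(yx)$, where the $y$ are rationals with denominator at most $Q$ and $\sum|c_y|\le3Q^4$, such that
\[
\Psi(\xi)=\int_U\psi(x)e(\xi\cdot h(x))\,d\nu(x)
\]
has the following properties. First, $\Psi(0)\ge1$. Second, for every $\xi\in\Q^k$ there is $B\in[0,3]$ with $|\Psi(\xi)-B|\le\frac12B+O((2/3)^K)$.
\end{Proposition}

\begin{proof}
Put $\lambda=1/(8\ell(d+1)\sqrt P)$. For every prime $p$ and $0\le t<K$ we shall construct a probability measure $\mu_{p,t}=\sum_{n\ge0}\Delta_{p,t,n}$ on $U_p$ with three properties.
\begin{enumerate}
\item[(L1)] $\Delta_{p,t,0}=\nu_0$. For $n\ge1$, $\Delta_{p,t,n}$ has level $n$, mass $0$ and total variation at most $2$.
\item[(L2)] For each $\xi\ne0$ there are $0\le A_0\le\dots\le A_K\le1$ such that $|\tilde\mu_{p,t}(\xi)-A_t|\le A_{t+1}-A_t$.
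\item[(L3)] The numbers $M_p=\sup_{t,\,\xi\ne0}\sum_np^{\lambda n}|\tilde\Delta_{p,t,n}(\xi)|$ satisfy $\prod_p\max(1,M_p)\le e^{CK}$.
\end{enumerate}
Each $\mu_{p,t}$ will have the form $\E\kappa_L$, where $L$ is a random index with finite mean, $\kappa_0=\nu_0$, and $\kappa_1,\kappa_2,\dots$ are probability measures of levels $0<n_1<n_2<\cdots$. We take $\Delta_{p,t,n_j}=\Prob(L\ge j)(\kappa_j-\kappa_{j-1})$, and $\Delta_{p,t,n}=0$ for the other $n\ge1$. Then (L1) holds.

\smallskip
\emph{Step 1: a random walk towards the root.} Let $L_t$ be the sum of $t$ independent copies of a variable $Z\in\{0,1,2,\dots\}$ with $\Prob(Z\ge n)=b_n$ for $n\ge1$. Consider $\mu_{p,t}=\E\nu_{L_t}$. By Lemma \ref{graded}, (L2) holds with $A_t=\Prob(L_t\ge j^*)$, because
\begin{equation}\label{walk}
|\tilde\mu_{p,t}(\xi)-A_t|\le\sum_{j<j^*}\Prob(L_t=j)\,b_{j^*-j}=A_{t+1}-A_t.
\end{equation}
For $j\ge1$ we have $p^{\lambda j}\Prob(L_t\ge j)\le\E p^{\lambda L_t}-\Prob(L_t=0)$. So \eqref{variation} gives
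\begin{equation}\label{cost}
M_p\le b_1+(1+Cp^{-1/2})\max_{t<K}\big(\E p^{\lambda L_t}-\Prob(L_t=0)\big).
\end{equation}
Furthermore,
\[
\E p^{\lambda Z}\le1+\lambda\log p\sum_{n\ge1}p^{\lambda n}b_n\le1+C\lambda\,p^{d\lambda-1/2}\log p.
\]
We have $P^{d\lambda}\ll1$, and $x^{d\lambda-1/2}\log x$ decreases for $x\ge P$. Hence, with $C$ independent of $C_1$,
\begin{equation}\label{moment}
\E p^{\lambda L_t}\le
\begin{cases}
\exp\big(CK\log p/\sqrt{pP}\big)&(p\le P),\\
\exp(CK\log P/P)&(p>P).
\end{cases}
\end{equation}
We use these measures for all $p\le P$. Since $\sum_{p\le P}p^{-1/2}\log p\ll\sqrt P\le K$, \eqref{cost} and \eqref{moment} give $\prod_{p\le P}\max(1,M_p)\le e^{CK}$.

\smallskip
\emph{Step 2: the primes $p>P$.} For these primes we arrange (L2) together with $M_p\le1$. Put $\eta=p^{-1/(2d+2)}$, so that $b_n\le C_0\eta^{2n}$ and $p^{2\ell\lambda}\le\eta^{-1/2}$.

If $h$ is of type I or odd, use the sequence $\nu_0,\sigma_0,\sigma_1,\dots$ from Lemma \ref{symmetric}, and put $\mu_{p,t}=\sum_{i\ge0}(1-\eta)\eta^i\sigma_i$. Its transform is real and independent of $t$. It is at least $\eta^{j^*}(1-\sum_{n\ge1}\eta^{-n}b_n)\ge0$. So (L2) holds with constant $A_t$. Also
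\[
M_p\ll p^{\lambda-1/2}+\sum_{i\ge1}\eta^ip^{\lambda(\ell i+1)}\ll\eta^{1/2},
\]
and so $M_p\le1$ if $C_1$ is large.

If $h$ is of type II, use the sequence $\nu_0,\sigma_0,\nu_2,\nu_3,\dots$, with $\sigma_0$ from Lemma \ref{sigma0}, and put
\[
\mu_{p,t}=(1-\eta)\sigma_0+\eta\,\E\nu_{2+L_t}.
\]
If $\xi$ has denominator $p$, the transform is the constant $(1-\eta)\tilde\sigma_0(\xi)+\eta\in[0,1]$. For larger denominators $\tilde\sigma_0(\xi)=0$, and the computation \eqref{walk} works with $A_t=\eta\,\Prob(2+L_t\ge j^*)$. Thus (L2) holds. By \eqref{variation} and \eqref{moment},
\[
M_p\ll p^{\lambda-1/2}+\eta p^{2\lambda}P^{C/C_1}\ll\eta^{1/4}
\]
for large $C_1$, and again $M_p\le1$.

In all other cases we keep $\mu_{p,t}=\E\nu_{L_t}$. Now $p^{-1/2}\le\log K/K$, and \eqref{moment} gives $\E p^{\lambda L_t}\le1+O(\log^3K/K)$. On the other hand, for large $C_1$,
\[
\Prob(L_t=0)\ge(1-C_0P^{-1/2})^K\ge K^{-1/2}.
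\]
So \eqref{cost} gives $M_p\le1-K^{-1/2}+O(\log^3K/K)\le1$. This completes the proof of (L1)--(L3).

\smallskip
\emph{Step 3: positivity.} Write $\xi\in(\Q/\Z)^k$ as the sum of its $p$-components $\xi_p$, and put $F_t(\xi)=\prod_p\tilde\mu_{p,t}(\xi_p)$. Let $B_t\in[0,1]$ be the product of the numbers $A_t$ from (L2) over the primes with $\xi_p\ne0$. Expanding the product and using (L2) gives $|F_t(\xi)-B_t|\le B_{t+1}-B_t$. Put $B=\sum_{t<K}(2/3)^tB_t$. Then
\begin{equation}\label{sector}
\Big|\sum_{t<K}(2/3)^tF_t(\xi)-B\Big|\le\sum_{t<K}(2/3)^t(B_{t+1}-B_t)\le\frac B2+(2/3)^{K-1}.
\end{equation}

\smallskip
\emph{Step 4: truncation.} For $r=\prod p^{n_p}\in\mathbb N$ let $\Delta_{t,r}=\bigotimes_p\Delta_{p,t,n_p}$, a measure on $U$, and let $\tilde\Delta_{t,r}(\xi)=\prod_p\tilde\Delta_{p,t,n_p}(\xi_p)$. Then $F_t(\xi)=\sum_r\tilde\Delta_{t,r}(\xi)$. By (L1), a term vanishes if $\xi_p=0$ for some $p\mid r$. So (L3) gives
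\[
\sum_{r>Q}|\tilde\Delta_{t,r}(\xi)|\le Q^{-\lambda}\prod_{p:\,\xi_p\ne0}M_p\le e^{-K}
\]
for a suitable $Q\le\exp(CK\sqrt P)$.

Let $\psi$ be the density of $\sum_{t<K}(2/3)^t\sum_{r\le Q}\Delta_{t,r}$ with respect to $\nu$. The density of $\Delta_{t,r}$ is given by a function of period $r$ bounded by $r\prod_{p\mid r}2\le r^2$. Its Fourier coefficients therefore have absolute sum at most $r^3$, and so $\sum|c_y|\le3Q^4$. Finally $\Psi(0)=\sum_{t<K}(2/3)^t\ge1$, and \eqref{sector} gives the second property.
\end{proof}

The next lemma supplies the real part of the construction.

\begin{Lemma}\label{real}
There is $\alpha=\alpha(d)>0$ such that, with $Y_j=Xe^{-j-1}$, every real polynomial $f$ with $f(0)=0$ satisfies $\big|\arg\sum_{j\ge0}e^{-\alpha j}I_{Y_j}(f)\big|\le\pi/3$.
\end{Lemma}

\begin{proof}
We have $\|f\|_{Y_{j+1}}\le\|f\|_{Y_j}/e$. Let $j^*$ be the least $j\ge0$ with $\|f\|_{Y_j}\le1$. For $j\ge j^*$ we have $I_{Y_j}(f)=1+O(e^{-(j-j^*)})$. For $j<j^*$, Lemma \ref{osc} gives $I_{Y_j}(f)\ll e^{-(j^*-j)/(d+1)}$. So, uniformly for $0<\alpha\le1/(2d+2)$, the sum equals $e^{-\alpha j^*}(\alpha^{-1}+O(1))$. It remains to take $\alpha$ small.
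\end{proof}

\begin{Proposition}\label{upper}
There is $c>0$ such that $\gamma_h(X)\ll(2/3)^K$ whenever $K\sqrt P\le c\log X$.
\end{Proposition}

\begin{proof}
Let $J=\lceil K/\alpha\rceil$, and take $\delta_1=\delta/4$ in Theorem \ref{ud}. By choosing $c$ small we can make $Q$ and $e^J$ smaller than any prescribed power of $X$. Put
\[
G(\theta)=\sum_{j<J}e^{-\alpha j}\sum_nw_{Y_j}(n)\psi(n)e(\theta\cdot h(n)).
\]
Only $n\in\A$ with $X^{1/2}\le n\le X$ occur, and for these $h(n)\ne0$. By Theorem \ref{ud}(i), $\operatorname{Re}G(0)\ge\frac12$. We claim that $\operatorname{Re}G(\theta)\ge-C(2/3)^K$ for all $\theta\in\mathbb R^k$. Granting this, $C(2/3)^K+\operatorname{Re}G$, divided by its value at $0$, is the required witness.

Suppose first that, for all $j<J$ and all frequencies $y$ of $\psi$, the polynomial $\theta\cdot h(x)+yx$ has no splitting of size at most $Y_j^{\delta_1}$ at scale $Y_j$. Then $G(\theta)\ll Q^4X^{-\delta_2/2}\le e^{-K}$.

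Otherwise $\theta\cdot h$ has a splitting $f_1+f_2$ of size at most $X^{\delta_1}Qe^{dJ}$ at all the scales $Y_j$, $j<J$. Theorem \ref{ud}(i) then applies to $(f_1+yx)+f_2$ for all $j$ and $y$. It gives
\begin{equation}\label{major}
G(\theta)=\int_U\psi\,e(f_1)\,d\nu\cdot\sum_{j<J}e^{-\alpha j}I_{Y_j}(f_2)+O(e^{-K}).
\end{equation}

Since $1,h_1,\dots,h_k$ are independent, there is a fixed rational linear function $\Pi$ of the non-constant coefficients with $\Pi(\theta\cdot h)=\theta$ for all $\theta$. Put $\xi=\Pi f_1\in\Q^k$ and $\beta=\Pi f_2=O(X^{-1/2})$. The non-constant coefficients of $f_1-\xi\cdot h=\beta\cdot h-f_2$ are rationals with denominator $O(X^\delta)$ and modulus $O(X^{-1/2})$. They must vanish. So in \eqref{major} we may take $f_1=\xi\cdot h$ and $f_2=\beta\cdot h$.

The first factor is now $\Psi(\xi)$. By Proposition \ref{arith}, it is within $O((2/3)^K)$ of a bounded number with argument in $[-\pi/6,\pi/6]$. Since $f_2(0)=O(X^{-1/2})$, Lemma \ref{real} shows that the second factor is within $O(e^{-K})$ of a bounded number with argument in $[-\pi/3,\pi/3]$. The product of two such numbers has non-negative real part, which proves the claim.
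\end{proof}

\begin{proof}[Proof of Theorem \ref{multi} and of the lower bounds for $\LL_h$ in Theorem \ref{main}]
For the three choices of $P$, Proposition \ref{upper} allows $K\asymp\log X$, $K\asymp(\log X)^{2/3}$ and $K\asymp\sqrt{\log X\log\log X}$, respectively. In the other direction, the Fourier coefficients of a witness have modulus at most $a_0$. Hence $\gamma_h(X)\ge1/(2X+1)$, and $\LL_h(X)\ll\log X$ always holds.
\end{proof}

\section{Asymmetric primes and lower bounds}

The following result completes the proof of Theorem \ref{main}.

\begin{Theorem}\label{lower}
Let $h\in\Z[x]$ be intersective. If $h$ is not of type I, then $\LL_h(X)\ll(\log X)^{2/3}$. If $h$ is of type III, then $\LL_h(X)\ll\sqrt{\log X\log\log X}$.
\end{Theorem}

For $0<\epsilon<1$ let $\Omega_\epsilon\subset\mathbb C$ be the convex hull of $1$, $i\epsilon$, $-i\epsilon$ and $-\epsilon^2$.

\begin{Lemma}\label{harnack}
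If $H$ is a polynomial with $\operatorname{Re}H\ge0$ on $\Omega_\epsilon$, then $\operatorname{Re}H(\frac12)\le e^{C/\epsilon}\operatorname{Re}H(0)$. The constant $C$ is absolute, and the degree of $H$ is unrestricted.
\end{Lemma}

\begin{proof}
By Harnack's inequality, $u=\operatorname{Re}H$ satisfies $|\nabla u(x)|\le2u(x)/\operatorname{dist}(x,\partial\Omega_\epsilon)$. For $0\le x\le\frac12$ this distance is at least $\frac13\min(\epsilon,x+\epsilon^2)$. The integral of its reciprocal over $[0,\frac12]$ is $O(1/\epsilon)$.
\end{proof}

\begin{Lemma}\label{pd}
Let $p$ be large, $j\ge1$ and $S_{j-1}\cap(-S_{j-1})=\emptyset$. Let $\epsilon\le cp^{-1/2}$ with $c$ small. For every $\zeta\in\Omega_\epsilon$, the function
\[
x\mapsto(1-\zeta)1_{p^j\mid x}+\zeta1_{p^{j-1}\mid x}
\]
agrees on $h(U_p)\cap\Z$ with a positive definite function on $\Z$.
\end{Lemma}

\begin{proof}
The function equals $1$ on $p^j\Z$, equals $\zeta$ on $p^{j-1}\Z\setminus p^j\Z$, and vanishes elsewhere. So the set of $\zeta$ for which the conclusion holds is convex, is closed under multiplication and contains $1$. It suffices to treat $\zeta=\pm i\epsilon$.

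The function $s=1_{S_{j-1}}-1_{-S_{j-1}}$ on $\F_p$ is real and odd. Its Fourier transform is therefore purely imaginary, and it is $O(\sqrt p)$ by Lemma \ref{sets}(i). Hence $1_{\{0\}}+\zeta s$ is positive definite on $\F_p$. Pull it back to $p^{j-1}\Z$ by $x\mapsto x/p^{j-1}\bmod p$, and extend it by zero to $\Z$. The result is positive definite. It has the required values because $s=1$ on $S_{j-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
Put $j_0=0$ if $h$ is of type III, and $j_0=1$ otherwise. Let $P$ be a large parameter. Let $\mathcal B$ be the set of primes $p\in(P,2P]$ with $S_j\cap(-S_j)=\emptyset$ for all $j\ge j_0$. By Lemma \ref{sets}, $\sum_{p\in\mathcal B}\log p\asymp P$. So there is $J$ with $2\le J\ll1+\log X/P$ and
\[
\prod_{p\in\mathcal B}p^J>\max_{n\le X}|h(n)|.
\]
Choose also an integer $q_0\ll P^d$ exceeding $|h(p)|$ for all $p\in\mathcal B$. Put $\epsilon=c(2P)^{-1/2}$, with $c$ as in Lemma \ref{pd}.

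Let $T$ be a witness for $D=\{h(n):n\in\A,\ n\le X\}$. For a function $\phi$ on $\Z$ put
\[
F(\phi)=a_0\phi(0)+\sum_{u\in D\setminus\{0\}}a_u\phi(u).
\]
If $\phi(u)=\int e(u\theta)\,d\sigma(\theta)$ on $D\cup\{0\}$ for a positive measure $\sigma$, then
\begin{equation}\label{pairing}
\operatorname{Re}F(\phi)=\int T\,d\sigma\ge\sigma(\{0\})\ge0.
\end{equation}
For a complex vector $\pi=(\pi_j)_{j_0\le j\le J}$ define
\[
\phi_\pi(x)=1_{q_0\mid x}\prod_{p\in\mathcal B}\sum_j\pi_j1_{p^j\mid x}.
\]
Let $\Theta_\zeta\pi$ be the vector obtained by moving mass $\zeta\pi_j$ from $j$ to $j-1$, simultaneously for all $j>j_0$.

Every element of $D\cup\{0\}$ divisible by $q_0$ lies in $h(U_p)$ for all $p\in\mathcal B$. Indeed, the only possible exceptions are the non-zero numbers $h(p)$ with $p\in\mathcal B$, and $q_0$ divides none of them. Now let $\pi$ be a probability vector and $\zeta\in\Omega_\epsilon$. By Lemma \ref{pd}, $\phi_{\Theta_\zeta\pi}$ agrees on $D\cup\{0\}$ with a positive definite function. By Herglotz's theorem and \eqref{pairing}, the polynomial $H(\zeta)=F(\phi_{\Theta_\zeta\pi})$ has non-negative real part on $\Omega_\epsilon$. So Lemma \ref{harnack} gives
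\begin{equation}\label{step}
\operatorname{Re}F(\phi_{\Theta_{1/2}\pi})\le e^{C\sqrt P}\operatorname{Re}F(\phi_\pi).
\end{equation}

Start with the point mass at $J$, for which $F(\phi_\pi)=a_0$, and apply \eqref{step} $n$ times. The resulting probability vector $\pi'$ satisfies
\[
1-\pi'_{j_0}\le\Prob\big(\operatorname{Bin}(n,\tfrac12)<J\big)\le2^J(3/4)^n\le\frac1{2|\mathcal B|}
\]
for some $n\ll J+\log P$. The function $\phi_{\pi'}$ is a convex combination of indicator functions of subgroups of $\Z$. It is thus positive definite, and the atom at $0$ of its spectral measure is its mean value. This mean is at least $(2q_0)^{-1}\prod_{p\in\mathcal B}p^{-j_0}$. By \eqref{pairing},
\[
\log\frac1{a_0}\ll\sqrt P\,(J+\log P)+j_0P\ll\frac{\log X}{\sqrt P}+\sqrt P\log P+j_0P.
\]
Take $P=(\log X)^{2/3}$ if $j_0=1$, and $P=\log X/\log\log X$ if $j_0=0$.
\end{proof}

\section{Examples and sets of recurrence}

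\begin{Proposition}\label{examples}
Let $h\in\Z[x]$ be intersective.
\begin{enumerate}[(i)]
\item If $h$ has a zero of odd multiplicity in $U_p$ for all large $p$, then $h$ is of type I. In particular this holds if $h$ has no repeated roots.
\item If $h(x)+h(y)$ is irreducible over $\mathbb C$, then $h$ is of type I or II.
\item If $h$ is the square of a polynomial in $\Z[x]$, then $h$ is of type III.
\item Let $g(x)=x^4+x^2$. Then $g(x)$ along $\mathbb N$ and $g(x\pm1)$ along $\mathcal P$ are of type II.
\end{enumerate}
\end{Proposition}

\begin{proof}
(i) If $m_z$ is odd, the set $a_z(\F_p^\times)^{m_z}$ in \eqref{Sj} is symmetric. So $S_\ell\cap(-S_\ell)\ne\emptyset$.

(ii) For large $p$, Weil's theorem gives a point on $h(x)+h(y)\equiv0$ with $xyh'(x)\not\equiv0$. By Hensel's lemma $\Sigma_p$ is infinite.

(iii) We have $\Sigma_p=\{0\}$ whenever $p\equiv3\pmod4$.

(iv) The critical values of $g$ are $0$ and $-\frac14$, and the quartic $g(x)+g(y)=0$ has four distinct points at infinity. Its only singularity is therefore a node at the origin. By B\'ezout's theorem it is irreducible, so (ii) applies. For $p\equiv3\pmod4$ the only root of $g$ in $\Z_p$ is the double root $0$. Then $S_\ell$ is the set of quadratic residues, which is disjoint from $-S_\ell$. So type I is excluded.
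\end{proof}

To justify Remark \ref{rest}, suppose that $h$ has none of the three types. By (ii), $h(x)+h(y)$ is reducible. Moreover some $\Sigma_p$ is finite and contains a number $u=h(x)=-h(y)\ne0$. If $h'(x)\ne0$ or $h'(y)\ne0$, the implicit function theorem makes $\Sigma_p$ infinite. So both $u$ and $-u$ are critical values.

\begin{proof}[Proof of Corollary \ref{powers}]
The map $h$ is intersective along $\mathcal P$, and it is odd when all $\alpha_i$ are odd. By Theorem \ref{multi}, it only remains to bound $\LL_h$ from above when some $\alpha_i$ is even. No coordinate of $h(p)$ vanishes. So the restriction of a witness for $h$ to the $i$-th axis is a witness for $h_i$ with the same constant term. Thus $\LL_h\le\LL_{h_i}$, and $h_i$ is of type III.
\end{proof}

We close with the consequence for recurrence, which makes Theorem \ref{old} effective in the form used in applications. Here $d^*$ denotes upper Banach density.

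\begin{Corollary}
Let $h\in\Z[x]^k$ be intersective along $\A$. There is $c>0$ such that the following holds for large $X$. Put $\epsilon(X)=X^{-c}$ if $h$ is odd or of type I, $\epsilon(X)=\exp(-c(\log X)^{2/3})$ if $h$ is of type II, and $\epsilon(X)=\exp(-c\sqrt{\log X\log\log X})$ otherwise.
\begin{enumerate}[(i)]
\item For every measure preserving $\Z^k$-action $(S^u)$ on a probability space and every measurable $A$ with $\mu(A)\ge\epsilon(X)$, there is $n\in\A$, $n\le X$, with $h(n)\ne0$ and $\mu(A\cap S^{-h(n)}A)>0$.
\item If $E\subset\Z^k$ and $d^*(E)\ge\epsilon(X)$, then $E-E$ contains a non-zero $h(n)$ with $n\in\A$, $n\le X$.
\end{enumerate}
\end{Corollary}

\begin{proof}
The spectral measure $\sigma$ of $1_A$ has mass $\mu(A)$ and satisfies $\sigma(\{0\})\ge\mu(A)^2$. If (i) fails, every witness satisfies $\mu(A)^2\le\int T\,d\sigma=a_0\mu(A)$. So $\mu(A)\le\gamma_h(X)$, which contradicts Theorems \ref{main} and \ref{multi} when $c$ is small. Part (ii) follows from (i) by Furstenberg's correspondence principle.
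\end{proof}

\begin{thebibliography}{FLMMR}

\bibitem[Ax]{Ax} J. Ax, \emph{The elementary theory of finite fields}, Ann. of Math. 88 (1968), 239--271.

\bibitem[BKMST]{BKMST} V. Bergelson, G. Kolesnik, M. Madritsch, Y. Son and R. Tichy, \emph{Uniform distribution of prime powers and sets of recurrence and van der Corput sets in $\Z^k$}, Israel J. Math. 201 (2014), 729--760.

\bibitem[BL]{BL} V. Bergelson and E. Lesigne, \emph{Van der Corput sets in $\Z^d$}, Colloq. Math. 110 (2008), 1--49.

\bibitem[Bo1]{Bo1} E. Bombieri, \emph{On exponential sums in finite fields}, Amer. J. Math. 88 (1966), 71--105.

\bibitem[Bo2]{Bo2} E. Bombieri, \emph{Le grand crible dans la th\'eorie analytique des nombres}, Ast\'erisque 18, 2nd ed., 1987.

\bibitem[CZ]{CZ} T. Cochrane and Z. Zheng, \emph{Pure and mixed exponential sums}, Acta Arith. 91 (1999), 249--278.

\bibitem[FL]{FL} S. Fan and A. Lott, preprint on the van der Corput property for squares, as described in \cite[Section 1]{FLMMR}.

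\bibitem[FLMMR]{FLMMR} S. Fan, A. Lott, \'A. Magyar, M. Matolcsi and I. Z. Ruzsa, \emph{On the van der Corput property for cubes}, arXiv:2611.05267.

\bibitem[Gr]{Gr} B. Green, \emph{On S\'ark\"ozy's theorem for shifted primes}, J. Amer. Math. Soc. 37 (2024), 1121--1201.

\bibitem[GT]{GT} B. Green and T. Tao, \emph{The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. 175 (2012), 465--540; erratum, ibid. 179 (2014), 1175--1183, and arXiv:1311.6170.

\bibitem[IK]{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc., 2004.

\bibitem[KM]{KM} T. Kamae and M. Mend\`es France, \emph{Van der Corput's difference theorem}, Israel J. Math. 31 (1978), 335--342.

\bibitem[Mo]{Mo} H. L. Montgomery, \emph{Ten Lectures on the Interface Between Analytic Number Theory and Harmonic Analysis}, CBMS 84, Amer. Math. Soc., 1994.

\bibitem[OAI]{OAI} OpenAI, \emph{A power saving for intersective polynomial differences with an exponent depending only on the degree}, preprint, 2026, github.com/openai/math.

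\bibitem[Sl]{Sl} S. Slijep\v cevi\'c, \emph{On van der Corput property of squares}, Glas. Mat. Ser. III 45 (2010), 357--372.

\end{thebibliography}

\end{document}
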